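\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Singularities of Hessian quotient equations]{Singularities of Hessian quotient equations: tangent planes and minimal submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the singular points of $k$-convex solutions to the $k$-Hessian and Hessian quotient equations with smooth positive right-hand side, in all dimensions and with no convexity assumption. A point is singular if and only if the solution is affine on a generalized minimal set through it. This extends Caffarelli's localization theorem from the Monge--Amp\`ere equation to every quotient $\sigma_k/\sigma_l$. These sets need not be flat: if $k-l\ge3$, every minimal submanifold of codimension $k-1$ is locally the singular set of a solution to $\sigma_k/\sigma_l=1$, and no other submanifold of that codimension is.
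\end{abstract}

\maketitle

\section{Introduction}

We study the interior singularities of solutions to
\begin{equation}\label{eq}
G(D^2u):=\Big(\frac{\sigma_k}{\sigma_l}\Big)^{\frac1{k-l}}(D^2u)=\psi(x)\quad\text{in }\Omega\subset\R^n,
\end{equation}
where $0\le l<k\le n$, $k\ge2$, and $\psi$ is smooth and positive. Here $\sigma_j(M)$ is the $j$-th elementary symmetric function of the eigenvalues of a symmetric matrix $M$, and $\sigma_0=1$. The equation is elliptic on the cone
\[
\Gamma_k=\{M:\sigma_j(M)>0,\ j=1,\dots,k\}.
\]
A \emph{solution} always means a continuous $k$-convex viscosity solution. That is, a $C^2$ function touching $u$ from above has Hessian in $\Gamma_k$ with $G\ge\psi$, and one touching from below has Hessian outside $\Gamma_k$ or with $G\le\psi$. The \emph{singular set} $\Sigma$ is the complement of the largest open set on which $u$ is smooth. Solutions are locally Lipschitz. We write $\partial u(x)$ for the Clarke subdifferential, the convex hull of the limits of $Du(y)$ as $y\to x$.

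\begin{definition}
A relatively closed subset $S$ of an open ball $B$ is \emph{$k$-minimal} if $D^2\varphi(x)\notin\Gamma_k$ whenever $\varphi\in C^2$ and $\varphi|_S$ has a local maximum at $x\in S$.
\end{definition}

A smooth submanifold of dimension $n-k+1$ is $k$-minimal exactly when it is minimal. For $k=n$, a convex set is $k$-minimal exactly when it has no extreme point in $B$. Taking $\varphi=|x|^2$ shows that a nonempty $k$-minimal set reaches $\partial B$. Our main result is the following.

\begin{theorem}\label{thm1}
Let $u$ be a solution to \eqref{eq}, let $B\Subset\Omega$ be a ball, and let $x_0\in B$. Then $x_0\in\Sigma$ if and only if there are an affine function $\pi$ and a $k$-minimal set $S\subset B$ such that
\[
x_0\in S\quad\text{and}\quad u=\pi\ \text{ on }S.
\]
In that case $S\subset\Sigma$. Moreover, $\pi$ and $S$ can be chosen so that $D\pi\in\partial u(x)$ for every $x\in S$ and $\mathcal H^{n-k+1}(S)>0$.
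\end{theorem}

Thus every singularity comes from a single plane that is tangent to the graph along a large set.

\begin{corollary}\label{cor}
\textup{(i)} If $\{x:p\in\partial u(x)\}$ is $\mathcal H^{n-k+1}$-null for each $p\in\R^n$, then $u$ is smooth. In particular, a $C^1$ solution with injective gradient is smooth.

\textup{(ii)} If $\mathcal H^{n-k+1}(\Sigma)=0$, then $\Sigma=\emptyset$.

\textup{(iii)} If $u_j$ are uniformly bounded smooth solutions and $|D^2u_j(x_0)|\to\infty$, then a subsequence converges locally uniformly to a solution that is affine on a $k$-minimal set through $x_0$.
\end{corollary}

The second theorem shows that $k$-minimal sets cannot be replaced by pieces of planes.

\begin{theorem}\label{thm2}
Let $S\subset\R^n$ be a smooth submanifold of dimension $n-k+1$.

\textup{(i)} If $S$ is the singular set of a solution $u$ to \eqref{eq}, then $S$ is minimal and $u$ is locally affine on $S$.

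\textup{(ii)} If $S$ is minimal and $k-l\ge3$, then near each point of $S$ there is a $C^1$ solution to $G(D^2u)=1$ whose singular set is exactly $S$. It is comparable to $\dist(\cdot,S)^{2-\frac2{k-l}}$.
\end{theorem}

For example, the equation $\sigma_3(D^2u)=1$ has local solutions in $\R^4$ that are singular along a catenoid, or along any smooth complex curve.

Whether \eqref{eq} has an interior Hessian estimate depends on $k-l$. For $\sigma_2=1$ the estimate is due to Heinz \cite{He} for $n=2$, Warren and Yuan \cite{WY} for $n=3$, Shankar and Yuan \cite{SY} for $n=4$, and Li and Wu \cite{LW1} for all $n$. Jiao and Sui \cite{JS}, whose paper is our starting point, proved it for $\sigma_2/\sigma_1=\psi(x,u)$ when $n=3$, and for semi-convex solutions when $n\ge4$. Qiu and Yan \cite{QY} settled all cases $k-l\le2$ with constant right-hand side, and Li and Wu \cite{LW2} gave another proof. For $k-l\ge3$ the estimate fails, by examples of Pogorelov \cite{Po}, Urbas \cite{U90} and Lu \cite{Lu}, which are singular along planes. What remains is to describe how it can fail.

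For the Monge--Amp\`ere equation the answer is classical. Solutions are smooth where they are strictly convex, and by Caffarelli's theorem \cite{Ca} a contact set with more than one point has no interior extreme point. For convex solutions of $k$-Hessian equations, contact sets and singular sets were studied by Mooney \cite{M21} and Hu \cite{Hu}. A general $k$-convex solution has no supporting planes. In that class one has the Pogorelov estimate of Chou and Wang \cite{CW}, which requires a $k$-convex barrier, regularity criteria such as that of Urbas \cite{U01}, and the $W^{2,1}$ regularity of Lyu \cite{Ly}. The closest precursor of our point of view is Mooney's theorem \cite{M25} that a solution to $\sigma_2=1$ cannot touch a harmonic function on a minimal hypersurface from below. To our knowledge, Theorem \ref{thm1} is new for nonconvex solutions with $k-l\ge3$, even for $\sigma_k(D^2u)=1$, and so are the curved examples in Theorem \ref{thm2}. The definition of a $k$-minimal set is modelled on S\l odkowski's local maximum sets \cite{Sl}.

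The proof of Theorem \ref{thm1} has two steps. The first attaches to each singular point a martingale $X_t$ that stays in $\Sigma$. It combines the doubling and partial regularity scheme of Qiu \cite{Q} and Shankar and Yuan \cite{SY}, the comparison functions of Li and Wu \cite{LW2}, and the stochastic control interpretation of concave equations \cite{Ga,Kr}.

The second step contains the main new idea. The covariance of $X_t$ is degenerate, and this gives an inequality of Cauchy--Schwarz type for $k$-convex Hessians. We average it over many scales, in the spirit of the classical logarithmic estimate for the planar Monge--Amp\`ere equation. It follows that averaged directional derivatives of $u$ have no martingale part along $X_t$, so they are monotone along each path. A tangent plane at one time is then tangent at all later times.

Section 2 contains the algebraic inequality and the known results that we use. Sections 3 and 4 carry out the two steps. The theorems are proved in Section 5, and the Appendix verifies some standard facts about martingales.

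\section{Preliminaries}

We write $F:M=\tr(FM)$ and $M(\xi,\xi)=\xi\cdot M\xi$. The following facts are standard \cite{CNS,Tr}. The cone $\Gamma_k$ is open and convex, and contains the orthogonal projections of rank at least $k$. The restriction of $M\in\Gamma_k$ to a hyperplane lies in $\Gamma_{k-1}$, and $|M|\le\tr M$. The function $G$ is concave, homogeneous of degree one, and tends to zero at $\partial\Gamma_k$. Also $DG>0$, and
\begin{equation}\label{conc}
DG(M_0):M\ge G(M)\quad\text{for }M_0,M\in\Gamma_k,\quad\text{with equality if }M=M_0.
\end{equation}
Since the characteristic polynomial has only real roots, we have:
\begin{itemize}
\item[(E1)] if $M\in\overline\Gamma_j$ has rank at most $j$, then $M\ge0$;
\item[(E2)] if $\sigma_i(M)=\sigma_{i+1}(M)=0$, then $M$ has rank less than $i$.
\end{itemize}

Consider the compact convex set
\[
\mathcal K=\{(F,a):\ \tr F=1,\ a\ge0,\ F:M\ge a\,G(M)\text{ for all }M\in\Gamma_k\}.
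\]
If $(F,a)\in\mathcal K$, then $F\ge0$ and $F:M>0$ on the open cone $\Gamma_k$. Testing with the projection onto $\ker F$ gives
\begin{equation}\label{rank}
\operatorname{rank}F\ge n-k+1.
\end{equation}

\begin{lemma}\label{alg}
Let $(F,a)\in\mathcal K$, and let $\xi\in\R^n$ lie outside the range of $F$. There is $N=N(F,a,\xi)$ such that for every $M\in\Gamma_k$ the number $H=M(\xi,\xi)+N\,F:M$ is nonnegative, and
\begin{align}
|F^{1/2}M\xi|^2&\le N\,(F:M)\,H,\label{alg1}\\
G(M)^2&\le N\,\big(F:M-a\,G(M)\big)\,H\qquad\text{if }a>0.\label{alg2}
\end{align}
\end{lemma}

\begin{proof}
Constants may depend on $F,a,\xi$. Let $T$ be the range of $F$, and put $j=k-\dim\ker F\ge1$. Write $\xi=z+y\nu$ with $z\in T$, $y>0$, and $\nu\in\ker F$ a unit vector. The restriction of $M$ to $T\oplus\R\nu$ is a block matrix
\[
\widetilde M=\begin{pmatrix}A&b\\ b^T&t\end{pmatrix}\in\Gamma_{j+1},\qquad A\in\Gamma_j,\qquad F:M=F:A .
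\]
We claim that, for a suitable $C_1$,
\begin{equation}\label{block}
t':=t+C_1F:M\ge0,\qquad |A|^2+|b|^2\le C\,(F:M)\,t'.
\end{equation}

If $A'\in\Gamma_j$ is a matrix on $T$, then $A'\oplus sI\in\Gamma_k$ for large $s$, so $F:A'>0$. Hence $A'-(F:A')I\notin\Gamma_j$, and $\sigma_j(A'-sI)=0$ for some $s\in[0,F:A']$. This gives
\begin{equation}\label{sj}
0\le\sigma_j(A')\le C|A'|^{j-1}F:A'\quad\text{for }A'\in\overline\Gamma_j.
\end{equation}
Suppose that $A'\in\overline\Gamma_j$, $|A'|=1$ and $F:A'=0$. Then $\sigma_j(A')=0$. Since $F>0$ on $T$, the matrix $A'$ is not nonnegative, so its rank exceeds $j$ by (E1). By (E2), neither $\sigma_{j-1}(A')$ nor $\sigma_{j+1}(A')$ vanishes, and Newton's inequality gives $\sigma_{j+1}(A')<0$. Moreover $D\sigma_j(A')>0$. Otherwise, after deleting one eigenvalue, $\sigma_{j-1}$ and therefore $\sigma_j$ would vanish, and (E2) would give rank less than $j$.

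By compactness, there is $c>0$ such that $F:A\le c|A|$ implies
\[
\sigma_{j+1}(A)\le-c|A|^{j+1},\qquad D\sigma_j(A)\ge c|A|^{j-1}I .
\]
In this case we use \eqref{sj} and the identity
\[
0<\sigma_{j+1}(\widetilde M)=\sigma_{j+1}(A)+t\,\sigma_j(A)-D\sigma_j(A)(b,b).
\]
They give $t>0$ and $|A|^2+|b|^2\le Ct\,F:A$. If instead $F:A>c|A|$, then $0<\tr A\le C\,F:A$. Since $\widetilde M\in\Gamma_2$, we have $t+\tr A>0$ and $|A|^2+2|b|^2\le2\tr A\,(t+\tr A)$. This proves \eqref{block}.

By \eqref{block} and Young's inequality,
\[
M(\xi,\xi)=y^2t+2y\,b\cdot z+A(z,z)\ge\tfrac12y^2t'-C\,F:M .
\]
So, for all large $N$,
\begin{equation}\label{tH}
t'+F:M\le CH .
\end{equation}
Since $|F^{1/2}M\xi|\le|Az+yb|$, we obtain \eqref{alg1}.

Now let $a>0$, and normalize $G(M)=1$. Let $M'\in\Gamma_{k-1}$ be the restriction of $M$ to $\nu^\perp$, and put $q_i=\sigma_i(M')/\sigma_{i-1}(M')$ for $1\le i\le k$. We have $F:M\ge a\,G(M+s\,\nu\otimes\nu)$ for all $s>0$. Letting $s\to\infty$ shows that $l\ge1$ and
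\[
F:M\ge aQ,\qquad Q:=(q_l\cdots q_{k-1})^{\frac1{k-l}} .
\]
By Newton's inequalities $iq_i$ is nonincreasing, so $Q\le q_l$ and $q_l-q_k\ge q_l/k$. The matrix $M'\oplus t$ is the average of $M$ and its reflection in $\nu^\perp$. Hence it lies in $\Gamma_k$, so $t+q_k>0$, and
\[
1\le G(M'\oplus t)^{k-l}=Q^{k-l}\,\frac{t+q_k}{t+q_l}.
\]
It follows that $q_l\ge Q\ge1$ and
\[
Q^{k-l}\ge1+\frac{q_l}{k(t^++q_l)}\ge1+\frac1{k(1+t^+)} .
\]
Thus $F:M-a\ge c/(1+t^+)$. Finally, $1+t^+\le a^{-1}F:M+t'\le CH$ by \eqref{tH}. This proves \eqref{alg2}.
\end{proof}

We use three known results on \eqref{eq}.

\smallskip
(D) \cite{CNS,Tr}. In a ball, with smooth boundary values and a positive right-hand side that is smooth up to the boundary, there is a solution that is smooth up to the boundary.

\smallskip
(G) \cite{Ch}, after scaling. A smooth solution in $B_r(x)$, $r\le1$, satisfies
\[
|Du(x)|\le C(n,k,l)\big(r^{-1}\operatorname{osc}_{B_r(x)}u+r\|\psi\|_{C^1}\big).
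\]

(S) \cite{Sa}. Let $Q$ be a quadratic polynomial with $D^2Q\in\Gamma_k$ and $G(D^2Q)=\psi(x)$. There are $\varepsilon,r_0,C>0$, depending on $Q$ and the equation, with the following property. If $r\le r_0$, every solution with $|u-Q|\le\varepsilon r^2$ in $B_r(x)$ is smooth in $B_{r/2}(x)$, and $|D^2u|\le C$ there.

\smallskip
For nonconstant $\psi$, one obtains (S) by applying Savin's theorem to $u-w$, where $w$ is the smooth solution equal to $Q$ on $\partial B_r(x)$. After quadratic rescaling, $w-Q\to0$ in $C^4$ as $r\to0$, by the implicit function theorem.

By (D) and comparison with smooth solutions, a solution $u$ is a uniform limit of smooth solutions in each ball $B\Subset\Omega$. So (G) holds for $u$ almost everywhere. Let the subscript $\delta$ denote the standard mollification. By concavity,
\begin{equation}\label{moll}
D^2u_\delta\in\Gamma_k,\qquad G(D^2u_\delta)\ge\psi_\delta .
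\end{equation}
The next lemma follows the argument of \cite[Section 4]{SY}.

\begin{lemma}\label{partial}
The singular set of a solution $u$ has Lebesgue measure zero. If smooth solutions $u_j$ converge locally uniformly to $u$, then $D^2u_j$ is uniformly bounded on compact sets disjoint from $\Sigma$.
\end{lemma}

\begin{proof}
The second assertion follows from (S). For the first, $|D^2u_\delta|\le\Delta u_\delta$ shows that $Du\in BV_{\rm loc}$. So for almost every $x$ there is a quadratic polynomial $Q$ such that the mean of $|u-Q|$ over $B_r(x)$ is $o(r^2)$; see \cite[Chapter 6]{EG}.

Let $\pi$ be the tangent function of $Q$ at $x$. The functions $w_r(z)=r^{-2}(u-\pi)(x+rz)$ are bounded in $L^1(B_1)$. Put $N_r=\operatorname{ess\,sup}(1-|z|)^{n+1}|Dw_r|$. Apply (G) in the ball of radius $(1-|z|)/4$ about $z$, and compare $w_r$ there with its means over balls of radius $\theta(1-|z|)$, where $\theta<1/4$. This gives
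\[
N_r\le C\theta N_r+C\theta^{-n}\|w_r\|_{L^1}+C .
\]
Taking $\theta$ small bounds $N_r$. Thus $w_r$ is uniformly Lipschitz in $B_{1/2}$, and therefore $\sup_{B_{r/2}(x)}|u-Q|=o(r^2)$. The viscosity inequalities give $D^2Q\in\Gamma_k$ and $G(D^2Q)=\psi(x)$. By (S), $x\notin\Sigma$.
\end{proof}

From now on we fix a ball $B\Subset\Omega$.

\begin{definition}
An \emph{admissible process} from $x\in B$ is a continuous martingale $(X_t)_{t\ge0}$ in $\R^n$, together with progressively measurable $(F_t,a_t)\in\mathcal K$, such that $X_0=x$ and $d\langle X\rangle_t=2F_t\,dt$. We denote by $\tau$ its exit time from $B$, and by $\mu$ the measure $d\mathbb P\,dt$ on $\{t<\tau\}$.
\end{definition}

For $\varphi\in C^2(\overline B)$, It\^o's formula gives
\begin{equation}\label{ito}
\E\varphi(X_\tau)-\varphi(x)=\int F:D^2\varphi(X)\,d\mu .
\end{equation}
The measure $\mu$ is finite and nonzero. The following facts are verified in the Appendix.

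\begin{lemma}\label{prob}
\textup{(a)} If $v\in C^\infty(\overline B)$ and $D^2v\in\Gamma_k$ on $\overline B$, there is an admissible process from each $x\in B$ with
$v(x)=\E v(X_\tau)-\int a\,G(D^2v(X))\,d\mu$.

\textup{(b)} A sequence of admissible processes from $x_i\to x\in B$ has a subsequence converging in law to an admissible process from $x$. If $\varphi_i\to\varphi$ and $f_i\to f$ in $C(\overline B)$, then along this subsequence $\E\varphi_i(X_\tau)$ and $\int af_i(X)\,d\mu$ converge to the corresponding quantities for the limit.

\textup{(c)} Given the past up to time $t_0$, almost surely on $\{\tau>t_0\}$ the conditional law of $(X_{t_0+t})_{t\ge0}$ is that of an admissible process from $X_{t_0}$.

\textup{(d)} Let $\Pi$ be the projection onto a coordinate subspace $\R^d$, $1\le d\le n$, and let $E\subset\R^d$ be a Borel null set. The corresponding principal minor of $F$ vanishes $\mu$-almost everywhere on $\{\Pi X\in E\}$.
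\end{lemma}

\section{The doubling inequality}

The test function below is that of \cite{CW,LW2}, and the splitting of indices follows \cite{SUW}. The margin $\delta$ allows a variable right-hand side for every $l$.

\begin{theorem}\label{doubling}
Let $u,v\in C^\infty(\overline B)$ have Hessians in $\Gamma_k$, let $K\subset B$ be compact, and let $\delta>0$. Suppose that
\[
G(D^2u)=\psi\ \text{ in }B,\qquad G(D^2v)\ge\psi+\delta\ \text{ in }B\setminus K .
\]
Put $\eta=v-u$. If $D=\{\eta>0\}\Subset B$ and $\eta+|Du|+|Dv|\le L$ in $D$, then
\[
\sup_D\eta^4|D^2u|\le C\big(1+\sup_K|D^2u|\big),\qquad C=C(n,\delta,L,\|\psi\|_{C^2}).
\]
\end{theorem}

\begin{proof}
Maximize $\eta^4e^{b|Du|^2/2}u_{\xi\xi}$ over $\overline D\times\mathbb S^{n-1}$, where $b>0$ is to be chosen. We may assume that the maximum point is not in $K$. Choose coordinates in which $\xi=e_1$ and $D^2u$ is diagonal at that point, with $\lambda_1\ge\dots\ge\lambda_n$. Then $DG$ is diagonal, with entries $0<f_1\le\dots\le f_n$. Put $w_i=u_{11i}/\lambda_1$. The first derivative condition is
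\begin{equation}\label{first}
4\eta_i/\eta+bu_i\lambda_i+w_i=0 .
\end{equation}
By \eqref{conc}, $\sum f_i\eta_{ii}\ge\delta$. The second derivative condition and the differentiated equation give
\begin{equation}\label{second}
0\ge\frac{4\delta}\eta-Cb-\frac C{\lambda_1}+b\sum f_i\lambda_i^2-\frac{G^{pq,rs}u_{pq1}u_{rs1}}{\lambda_1}-\sum f_i\Big(w_i^2+\frac{4\eta_i^2}{\eta^2}\Big).
\end{equation}
Let $J=\{i:f_i>10f_1,\ \lambda_i\ge-\lambda_1/5\}$. By concavity and the formula for the second derivatives of a symmetric function,
\[
-\frac{G^{pq,rs}u_{pq1}u_{rs1}}{\lambda_1}\ge2\sum_{i\in J}\frac{(f_i-f_1)\lambda_1}{\lambda_1-\lambda_i}\,w_i^2\ge\frac32\sum_{i\in J}f_iw_i^2 .
\]
For $i\in J$, \eqref{first} gives $4\eta_i^2/\eta^2\le\frac12w_i^2+\frac12b^2L^2\lambda_i^2$. For $i\notin J$ it gives $w_i^2\le C\eta^{-2}+2b^2L^2\lambda_i^2$, and in this case $f_i\le25\lambda_1^{-2}\sum_pf_p\lambda_p^2$. Hence \eqref{second} becomes
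\[
0\ge\frac{4\delta}L-Cb-\frac C{\lambda_1}+\Big(b-2b^2L^2-\frac C{(\eta\lambda_1)^2}\Big)\sum f_i\lambda_i^2 .
\]
Choose $b\le1/(4L^2)$ with $Cb\le2\delta/L$. Then $\eta\lambda_1\le C$ at the maximum point. Since $|D^2u|\le n\lambda_1$, the theorem follows.
\end{proof}

\begin{proposition}\label{extremal}
Let $u$ be a solution and $x_0\in\Sigma\cap B$. There is an admissible process from $x_0$ such that
\begin{equation}\label{ext}
\E u(X_\tau)=u(x_0)+\int a\,\psi(X)\,d\mu,\qquad\det F=0\quad\mu\text{-a.e.}
\end{equation}
\end{proposition}

\begin{proof}
Take $\delta>0$ and $\zeta\in C_c^\infty(B\setminus\Sigma)$ with $0\le\zeta\le\frac12\inf_B\psi$. Let smooth functions $\varphi_j$ converge uniformly to $u$ on $\partial B$. By (D), solve
\[
G(D^2u_j)=\psi,\quad G(D^2v_j)=\psi+\delta-\zeta\quad\text{in }B,\qquad u_j=v_j=\varphi_j\quad\text{on }\partial B .
\]
By comparison, $u_j\to u$ and $v_j\to v$ uniformly on $\overline B$, where $v=u$ on $\partial B$.

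We claim that $v(x_0)\le u(x_0)$. Suppose instead that $v(x_0)-u(x_0)=4d>0$. For large $j$, the set $\{v_j-2d>u_j\}$ lies in $\{v-u>d\}\Subset B$, where (G) bounds the gradients. Lemma \ref{partial} bounds $D^2u_j$ on $K=\operatorname{supp}\zeta$. Theorem \ref{doubling}, applied to $u_j$ and $v_j-2d$, then bounds $D^2u_j$ in a fixed neighbourhood of $x_0$. By the Evans--Krylov and Schauder estimates, $u$ is smooth there. This contradiction proves the claim.

Now let $\delta\to0$, and let $\zeta$ converge uniformly to
\[
\zeta_*=\min\big\{\tfrac12\textstyle\inf_B\psi,\ \dist(\cdot,\Sigma\cup\partial B)\big\}.
\]
At each stage apply Lemma \ref{prob}(a) to $v_j$, with $j$ large. By the claim and Lemma \ref{prob}(b), a limit process satisfies
\[
\E u(X_\tau)-\int a\,(\psi-\zeta_*)(X)\,d\mu\le u(x_0).
\]
By \eqref{moll}, the function $q_\varepsilon=F:D^2u_\varepsilon(X)-a\psi_\varepsilon(X)$ is nonnegative. By \eqref{ito},
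\[
0\le\lim_{\varepsilon\to0}\int q_\varepsilon\,d\mu=\E u(X_\tau)-u(x_0)-\int a\psi(X)\,d\mu\le-\int a\zeta_*(X)\,d\mu\le0 .
\]
This proves the equality in \eqref{ext}, and shows that $a=0$ almost everywhere on $\{X\notin\Sigma\}$. On that set $q_\varepsilon\to F:D^2u(X)>0$, so it is $\mu$-null by Fatou's lemma. Since $|\Sigma|=0$, Lemma \ref{prob}(d) gives $\det F=0$ almost everywhere.
\end{proof}

\section{Propagation of tangent planes}

\begin{theorem}\label{rigid}
Let $u$ be a solution, and let an admissible process from $x_0$ satisfy \eqref{ext}. There is a bounded Borel map $p:B\to\R^n$ such that, for each $t_0>0$, almost surely on $\{\tau>t_0\}$,
\[
u(X_t)=u(X_{t_0})+p(X_{t_0})\cdot(X_t-X_{t_0}),\qquad p(X_{t_0})\in\partial u(X_t)\qquad\text{for }t_0\le t<\tau .
\]
\end{theorem}

\begin{proof}
All processes are stopped at $\tau$. Let $L$ be a Lipschitz constant of $u$ near $\overline B$. For small $\delta>0$ and small $h\in\R^n$, put
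\[
q_{\delta,h}=F:D^2u_\delta(X+h)-a\,\psi_\delta(X+h).
\]
By \eqref{moll}, \eqref{ito}, \eqref{ext} and the Lipschitz continuity of $u$ and $\psi$,
\begin{equation}\label{drift}
q_{\delta,h}\ge0,\qquad\int q_{\delta,h}\,d\mu\le C(\delta+|h|).
\end{equation}

\textbf{Step 1. Averaging over scales.}
Let $\hat\mu=\mu\otimes d\xi$, where $\xi$ ranges over the unit ball $B_1$. Let $Z_N$ be the set on which $(F_t,a_t,\xi)$ satisfies the conclusions of Lemma \ref{alg} with the constant $N$. These sets are measurable and increase with $N$. Since $\det F=0$, their union has full $\hat\mu$-measure.

Fix $N$ and a small $\varepsilon$, and take $\delta=\varepsilon^3$. For $\varepsilon^2\le s\le\varepsilon$, put
\[
M_s=D^2u_\delta(X+s\xi),\qquad H_s=M_s(\xi,\xi)+N\,F:M_s .
\]
Since $M_s(\xi,\xi)$ is the $s$-derivative of $\xi\cdot Du_\delta(X+s\xi)$, its integral in $s$ is at most $2L$. Together with \eqref{drift}, this gives
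\[
\int_{Z_N}\int_{\varepsilon^2}^{\varepsilon}H_s\,ds\,d\hat\mu\le C_N,\qquad
\int\!\!\int_{\varepsilon^2}^{\varepsilon}q_{\delta,s\xi}\,\frac{ds}{s^2}\,d\hat\mu\le C|\log\varepsilon| .
\]
As $H_s\ge0$ on $Z_N$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{log}
\int_{Z_N}\int_{\varepsilon^2}^{\varepsilon}\big(q_{\delta,s\xi}\,H_s\big)^{1/2}\,\frac{ds}s\,d\hat\mu\le C_N|\log\varepsilon|^{1/2}.
\end{equation}
The measure $ds/s$ has the larger mass $|\log\varepsilon|$ on this interval. On $Z_N\cap\{a>0\}$, \eqref{alg2} and \eqref{moll} bound $q_{\delta,s\xi}H_s$ below by a positive constant independent of $\varepsilon$. Letting $\varepsilon\to0$ and then $N\to\infty$, we conclude that
\[
a=0\quad\mu\text{-a.e.}
\]

\textbf{Step 2. The martingale parts.}
Now $u(X_t)$ is a bounded submartingale with constant expectation, so it is a martingale. With $c=L(\delta+|h|)$, the process
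\[
Y_t=u_\delta(X_t+h)-u(X_t)+c
\]
is therefore a submartingale with values in $[0,2c]$. It\^o's formula for $Y^2$ gives $\E\langle Y\rangle_\tau\le4c^2$. Subtracting two such processes, we get
\begin{equation}\label{L2}
\big\|F^{1/2}\big(Du_\delta(X+h)-Du_{\delta'}(X)\big)\big\|_{L^2(\mu)}\le C(\delta+\delta'+|h|).
\end{equation}

With $\delta=\varepsilon^3$ and $\varepsilon^2\le r\le\varepsilon$, define
\[
g(r)=r^{-1}F^{1/2}\big(Du_\delta(X+r\xi)-Du_\delta(X)\big).
\]
By \eqref{L2}, $\|g(r)\|_{L^2(\hat\mu)}\le C$. Since $rg(r)=\varepsilon^2g(\varepsilon^2)+\int_{\varepsilon^2}^rF^{1/2}M_s\xi\,ds$, Fubini's theorem gives
\[
\int_{\varepsilon^2}^{\varepsilon}|g(r)|\,\frac{dr}r\le|g(\varepsilon^2)|+\int_{\varepsilon^2}^{\varepsilon}|F^{1/2}M_s\xi|\,\frac{ds}s .
\]
Integrate over $Z_N$, and use \eqref{alg1} and \eqref{log}, where now $q_{\delta,s\xi}=F:M_s$. We find $r\in[\varepsilon^2,\varepsilon]$ such that
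\[
\int_{Z_N}|g(r)|\,d\hat\mu\le C_N|\log\varepsilon|^{-1/2}.
\]
Take $N=j$ and $\varepsilon=\varepsilon_j$ sufficiently small. This gives $r_j\to0$ and $\delta_j$ with $\delta_j/r_j\to0$, for which the corresponding functions $g_j$ are bounded in $L^2(\hat\mu)$ and tend to zero in measure. Hence $g_j\to0$ weakly in $L^2(\hat\mu)$. By Mazur's lemma there are finite convex combinations with
\begin{equation}\label{mazur}
\sum_{j\ge i}c_{ij}\,g_j\to0\quad\text{in }L^2(\hat\mu)\text{ as }i\to\infty .
\end{equation}

\textbf{Step 3. Monotonicity.}
For $x\in\overline B$ and $|\xi|\le1$, define
\[
J_i(x,\xi)=\sum_jc_{ij}\,\frac{u_{\delta_j}(x+r_j\xi)-u_{\delta_j}(x)}{r_j},\qquad U_i=\sum_jc_{ij}\,u_{\delta_j}.
\]
As a function of $\xi$, $J_i$ is $L$-Lipschitz, vanishes at $0$, and has Hessian in $\Gamma_k$. Also $U_i\to u$ uniformly.

Apply It\^o's formula to $J_i(X_t,\xi)$. By \eqref{mazur} and Doob's inequality, the supremum in $t$ of the absolute value of its martingale part tends to zero in $L^2(d\mathbb P\,d\xi)$. Its drift is at least $-\sum_jc_{ij}\,q_{\delta_j,0}/r_j$, which tends to zero in $L^1(\mu)$ by \eqref{drift}. Therefore
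\begin{equation}\label{almost}
J_i(X_t,\xi)\ge J_i(X_s,\xi)-e_i(\xi)\qquad\text{for all }0\le s\le t\le\tau,
\end{equation}
where $e_i\to0$ in $L^1(d\mathbb P\,d\xi)$. Put $P_i=DU_i(X)$. By \eqref{L2}, $F^{1/2}P_i$ converges in $L^2(\mu)$, and $F^{1/2}(D_\xi J_i(X,\xi)-P_i)\to0$ in $L^2(\hat\mu)$. Pass to a subsequence such that $e_i\to0$ almost everywhere and, $\mu$-almost everywhere,
\begin{equation}\label{tang}
F^{1/2}P_i\text{ converges},\qquad F^{1/2}\big(D_\xi J_i(X,\cdot)-P_i\big)\to0\text{ in }L^2(B_1).
\end{equation}
Define
\[
J(x,\xi)=\limsup_{i\to\infty}J_i(x,\xi),\qquad K(x)=\{p\in\R^n:p\cdot\xi\le J(x,\xi)\text{ for all }|\xi|\le1\}.
\]
The set $K(x)$ is compact and convex, and may be empty. Since $\delta_j/r_j\to0$, the number $J(x,\xi)$ is at most the upper derivative of $u$ at $x$ in the direction $\xi$. Hence $K(x)\subset\partial u(x)$. By \eqref{almost} and continuity in $\xi$, almost surely $J(X_t,\xi)$ is nondecreasing in $t$ for every $\xi$. Thus
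\begin{equation}\label{mono}
K(X_s)\subset K(X_t)\qquad\text{for }0\le s\le t\le\tau .
\end{equation}

\textbf{Step 4. The tangent plane.}
Fix a path and a time $t$ at which \eqref{tang} holds, and let $T$ be the range of $F_t$. Let $(J_*,P_*)$ be any cluster point of $(J_i(X_t,\cdot),P_i)$ in $C(\overline B_1)\times\R^n$. By \eqref{tang}, $J_*(\xi)-P_*\cdot\xi$ is constant in the directions of $T$. The Hessians of the mollifications of $J_*$ lie in $\overline\Gamma_k$, and by \eqref{rank} they have rank at most $k-1$. So $J_*$ is convex, by (E1).

The function $J(X_t,\cdot)$ is the supremum of these cluster points. Hence it is convex, and $K(X_t)\ne\emptyset$. For $\xi\in T\cap B_1$ we have $J(X_t,\xi)=\lim P_i\cdot\xi$, which is linear in $\xi$. Testing with $\pm\xi$ gives
\begin{equation}\label{Pp}
F_t^{1/2}(P_i-p)\to0\qquad\text{for every }p\in K(X_t).
\end{equation}

Let $p(x)$ be the point of least norm in $K(x)$, and put $p(x)=0$ if $K(x)$ is empty. This is a bounded Borel map. Fix $t_0>0$, and work on $\{\tau>t_0\}$. Almost surely $K(X_s)\ne\emptyset$ for almost every $s<t_0$. So \eqref{mono} gives
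\[
p_0:=p(X_{t_0})\in K(X_t)\subset\partial u(X_t)\qquad\text{for }t_0\le t<\tau .
\]
Since $p_0$ is known at time $t_0$, It\^o's formula gives
\[
U_i(X_t)-U_i(X_{t_0})-p_0\cdot(X_t-X_{t_0})=\int_{t_0}^t(P_i-p_0)\cdot dX+\int_{t_0}^t\sum_jc_{ij}\,q_{\delta_j,0}\,ds .
\]
The stochastic integral tends to zero in $L^2$, by \eqref{Pp} and dominated convergence. The last integral tends to zero in $L^1$, by \eqref{drift}. Letting $i\to\infty$ and using the continuity of the paths completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that $u=\pi$ on a $k$-minimal set $S$. If $u$ were smooth near $x\in S$, then $\varphi=u-\pi$ would vanish on $S$ and have Hessian in $\Gamma_k$ at $x$. This is impossible, so $S\subset\Sigma$.

Conversely, let $x_0\in\Sigma$. For an affine function $\pi$, put
\[
E_\pi=\{x\in B:u(x)=\pi(x),\ D\pi\in\partial u(x)\}.
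\]
Let $S_\pi\subset E_\pi$ be the set of starting points of admissible processes that almost surely stay in $E_\pi$ for $t<\tau$. We first note that
\begin{equation}\label{closed}
x_i\in S_{\pi_i},\quad x_i\to x\in B,\quad\pi_i\to\pi\qquad\Longrightarrow\qquad x\in S_\pi .
\end{equation}
Indeed, by Lemma \ref{prob}(b) and Skorokhod's representation, we may assume that the corresponding paths converge locally uniformly, almost surely. If $t$ precedes the exit time of the limit path, it precedes that of the $i$-th path for large $i$. Since the graph of $\partial u$ is closed, \eqref{closed} follows.

Take the process of Proposition \ref{extremal}. By Theorem \ref{rigid} and Lemma \ref{prob}(c), almost surely on $\{\tau>t_0\}$ the point $X_{t_0}$ belongs to $S_{\pi'}$, where
\[
\pi'(x)=u(X_{t_0})+p(X_{t_0})\cdot(x-X_{t_0}).
\]
These affine functions form a bounded family, and $X_{t_0}\to x_0$ as $t_0\to0$. By \eqref{closed}, $x_0\in S:=S_\pi$ for some $\pi$, and $S$ is relatively closed in $B$.

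Let $x\in S$, and take a process from $x$ that stays in $E_\pi$. By Lemma \ref{prob}(c), almost surely $X_t\in S$ for all rational $t<\tau$, and hence for all $t<\tau$. Suppose that $D^2\varphi(x)\in\Gamma_k$. Let $\tau'$ be the exit time from a small ball about $x$. It\^o's formula gives $\E\varphi(X_{\tau'})>\varphi(x)$, so $\varphi|_S$ has no local maximum at $x$. Thus $S$ is $k$-minimal.

Finally, by \eqref{rank}, some principal minor of $F$ of order $n-k+1$ is positive on a set of positive $\mu$-measure. By Lemma \ref{prob}(d), the corresponding projection of $S$ has positive Lebesgue measure. Hence $\mathcal H^{n-k+1}(S)>0$.
\end{proof}

Parts (i) and (ii) of Corollary \ref{cor} follow at once. In (iii), a subsequence converges to a solution by (G), and $x_0$ is a singular point of the limit by Lemma \ref{partial}.

\begin{proof}[Proof of Theorem \ref{thm2}]
Near a point of $S$, choose a parametrization $\Phi(z)$, $z\in\R^{n-k+1}$, and an orthonormal normal frame $\nu_1(z),\dots,\nu_{k-1}(z)$. We use the coordinates $(z,y)$ given by
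\[
x=\Phi(z)+\sum_\alpha y_\alpha\nu_\alpha(z).
\]
Let $\Pi=\Pi(z)$ be the projection onto the tangent space of $S$. On $S$ we have $\Pi:D^2\varphi=\Delta_S\varphi-\vec H\cdot D\varphi$, where $\vec H$ is the mean curvature vector.

(i) If $\Pi:D^2\varphi>0$ at $x\in S$, then $\varphi+\Lambda|y|^2$ has Hessian in $\Gamma_k$ at $x$ for large $\Lambda$. Indeed, its $\sigma_j$ grows like $\Lambda^j$ for $j<k$, and its $\sigma_k$ is $(2\Lambda)^{k-1}\,\Pi:D^2\varphi+O(\Lambda^{k-2})$.

By Theorem \ref{thm1}, $x$ lies in a $k$-minimal set $S'\subset S\cap B$ on which $u$ is affine. Taking $\varphi=\pm y_\alpha$, which vanishes on $S'$, shows that $\vec H(x)=0$. Thus $S$ is minimal, and no function with $\Delta_S\varphi>0$ has a local maximum on $S'$.

Suppose that $S'$ does not contain the component of $S\cap B$ through $x$. Then some small open geodesic ball of $S$ is disjoint from $S'$ and touches it. Let $d$ be the distance to its centre. For large $\Lambda$, the function $e^{-\Lambda d^2}$ is strictly subharmonic at the touching point and has a local maximum on $S'$ there. This contradiction shows that $u$ is affine on that component.

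(ii) Minimal submanifolds are real analytic, so we may take $\Phi$ and $\nu_\alpha$ analytic. Write $y=r\theta$ with $\theta\in\mathbb S^{k-2}$. We look for a solution of the form
\[
u=r^\gamma g(z,\theta,r),\qquad\gamma=2-\frac2{k-l}\in(1,2),
\]
where $g$ is analytic near $\{0\}\times\mathbb S^{k-2}\times\{0\}$. The vector fields $r\partial_{y_\alpha}$ are analytic in $(\theta,r)$ across $r=0$. Therefore
\[
N_{\alpha\beta}=r^{2-\gamma}u_{y_\alpha y_\beta},\qquad C_{\alpha i}=r^{1-\gamma}u_{y_\alpha z_i},\qquad p_\alpha=r^{1-\gamma}u_{y_\alpha}
\]
are linear functions of the $2$-jet of $g$, with analytic coefficients. None of them involves $g_{z_iz_j}$. By the chain rule, $\mathcal M=r^{2-\gamma}D^2u$ is given by
\begin{align*}
\mathcal M={}&N_{\alpha\beta}\,Dy_\alpha\otimes Dy_\beta+r\,C_{\alpha i}(Dy_\alpha\otimes Dz_i+Dz_i\otimes Dy_\alpha)\\
&+r\,p_\alpha D^2y_\alpha+r^2\big(g_{z_iz_j}\,Dz_i\otimes Dz_j+g_{z_i}D^2z_i\big).
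\end{align*}
We regard $\mathcal M$ as an analytic function of $(z,\theta,r)$ and of the independent jet variables.

At $r=0$ we have $Dy_\alpha=\nu_\alpha$. So $\mathcal M$ equals $N_{\alpha\beta}\,\nu_\alpha\otimes\nu_\beta$, which has rank at most $k-1$. At this matrix $\sigma_k=0$ and $D\sigma_k=(\det N)\Pi$. Next, $\Pi Dy_\alpha=O(r)$, and $\Pi:D^2y_\alpha=O(r)$ because $S$ is minimal. Hence $\Pi:\mathcal M=O(r^2)$. By Taylor's formula, $\sigma_k(\mathcal M)=O(r^2)$ for all values of the jet variables. It follows that
\[
\mathcal E=r^{-2}\sigma_k(\mathcal M)-\sigma_l(\mathcal M)
\]
is analytic across $r=0$. Since $(k-l)(2-\gamma)=2$, for $r>0$ the equation $\mathcal E=0$ is equivalent to $\sigma_k(D^2u)=\sigma_l(D^2u)$.

The variable $g_{z_1z_1}$ enters $\mathcal M$ only through the rank one term $r^2g_{z_1z_1}Dz_1\otimes Dz_1$. So $\mathcal E$ is affine in this variable, with coefficient $(\det N)|Dz_1|^2$ at $r=0$. Prescribe
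\[
g=1,\quad g_{z_1}=0\qquad\text{on }\{z_1=0\}.
\]
For these data $N=\gamma\big(I+(\gamma-2)\,\theta\otimes\theta\big)$, which is positive definite because $\gamma>1$. Thus $\mathcal E=0$ can be solved for $g_{z_1z_1}$, and the Cauchy--Kovalevskaya theorem gives an analytic solution near each point $(0,\theta,0)$. By uniqueness and the compactness of $\mathbb S^{k-2}$, these local solutions define one function $g$ for small $|z|$ and $|r|$.

Shrink the neighbourhood so that $\frac12\le g\le2$ and $\sigma_j(\mathcal M)>0$ for $j\le k-1$. Then $\sigma_k(\mathcal M)=r^2\sigma_l(\mathcal M)>0$ for $r>0$. So $u$ is a smooth solution off $S$, with $D^2u\in\Gamma_k$.

Across $S$ the function $u$ is $C^1$, with $u=0$ and $Du=0$ on $S$. Since $\gamma<2$, no $C^2$ function touches $u$ from above at a point of $S$. If $\varphi$ touches $u$ from below at such a point, then $\Pi:D^2\varphi=\Delta_S\varphi\le0$. A matrix in $\Gamma_k$ has positive trace on every subspace of dimension $n-k+1$, so $D^2\varphi\notin\Gamma_k$. Hence $u$ is a solution, and its singular set is $S$.
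\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{prob}]
We identify a process with the law of $(X,V,A)$ on continuous paths, where $V_t=\int_0^tF\,ds$ and $A_t=\int_0^ta\,ds$. Admissibility means that $X$ and $X\otimes X-2V$ are martingales and that the difference quotients of $(V,A)$ lie in $\mathcal K$. Let $B=B_R(0)$. Since $|X_t|^2-2t$ is a martingale, at any time the conditional expectation of the remaining time in $B$ is at most $R^2/2$. So $\tau$ has exponential tails, uniformly over all admissible processes.

(a) Put $a=1/\tr DG(D^2v)$ and $F=a\,DG(D^2v)$. Extend both to $\R^n$ by the nearest point projection onto $\overline B$. By \eqref{conc}, $(F,a)\in\mathcal K$ and $F:D^2v=a\,G(D^2v)$ in $B$. Solve $dX=\sqrt{2F(X)}\,dW$, with $W$ a Brownian motion, and apply \eqref{ito}.

(b) The bound $\E|X_t-X_s|^4\le C|t-s|^2$ gives tightness and uniform integrability. As $\mathcal K$ is closed and convex, the conditions defining admissibility pass to the limit. For $t>\tau$, the quantity $|X_t|^2-R^2$ is the sum of $2(t-\tau)$ and a continuous martingale starting from zero. Almost surely such a martingale is nonnegative at arbitrarily small positive times. So the path leaves $\overline B$ immediately after $\tau$, and $\tau$ is continuous at almost every limit path. Together with the tail bound, this gives the convergence of the expectations.

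(c) Regular conditional distributions preserve the martingale property \cite[Section 1.2]{SV}, and the condition on $(V,A)$ holds path by path.

(d) Krylov's estimate \cite[Section 2.2]{Kr} states the following. If $Y$ is a continuous martingale in $\R^d$ with $d\langle Y\rangle=2F'\,dt$ and $F'$ bounded, and if $Y$ stays in a ball of radius $R$ up to a stopping time $\tau$, then
\[
\E\int_0^\tau(\det F')^{1/d}f(Y_t)\,dt\le C(d,R)\,\|f\|_{L^d}
\]
for every Borel function $f\ge0$. Apply this with $Y=\Pi X$ and $f=\mathbf 1_E$.
\end{proof}

\end{document}
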